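\documentclass[12pt]{amsart}
\usepackage{amscd,amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\KS}{{\rm KS}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\ov}{\widetilde}

\begin{document}

\title[Lagrangian subvarieties of abelian varieties]
{Lagrangian Subvarieties of Abelian Varieties and the Kuga--Satake Construction}
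\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For a complex abelian variety $A$ of dimension $2n$ with a nondegenerate holomorphic $2$-form $\omega$, a subvariety $X\subset A$ of dimension $n$ is called Lagrangian if $\omega$ vanishes on it. The obvious examples are products of curves in products of abelian surfaces. F. Bogomolov and Y. Tschinkel constructed in \cite{BT} Lagrangian surfaces which are not fibred over a curve of genus $\ge 2$. Their motive was that such a surface still has a fundamental group with a nontrivial nilpotent tower. Other Lagrangian surfaces were found by F. Bastianelli, G. P. Pirola and L. Stoppino (\cite{BPS}) and by C. Schoen (\cite{S}), whose family includes examples in simple abelian fourfolds. In the opposite direction, E. Amerik and F. Campana (\cite{AC}, Section 5) observed that a Hodge-general abelian variety of dimension $>2$ has no Lagrangian submanifold, and discussed the problem of which abelian varieties, in particular which simple ones, have one. In this paper we give {\it a complete solution of this problem for subvarieties when $n$ is odd, and a negative answer for simple abelian varieties whenever $n$ is not a power of $2$}. No genericity is assumed on $A$, and $X$ may be singular.

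Call $X$ indecomposable if the pair $(A,X)$ is not a product up to isogeny (cf. Definition \ref{defdec}). This is automatic when $A$ is simple. We show first that $\omega$ is then, up to a scalar, the only holomorphic $2$-form of $A$ vanishing on $X$ (cf. Proposition \ref{propdec}). Hence $\omega$ generates a rational Hodge structure $T\subset H^2(A,\Q)$ with $h^{2,0}=1$. The nondegeneracy of $\omega$ turns out to determine all the weights of the Hodge group on $H^1(A)$, and one gets an isogeny
$$A^a\sim \KS(T)^b\qquad (a,b>0),$$
where $\KS(T)$ is the {\it Kuga--Satake variety} of $T$ (cf. Theorem \ref{thmmain}). The dimension of $\KS(T)$ is a power of $2$. Thus {\it a simple abelian variety containing a Lagrangian subvariety has dimension a power of $2$}. For all other simple $A$ of dimension $2n$, the restriction of holomorphic $2$-forms to any subvariety of dimension $\ge n$ is injective (cf. Corollary \ref{corsimple}).

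When $n$ is odd the necessary condition is also sufficient: {\it $A$ contains an indecomposable Lagrangian subvariety if and only if it is isogenous to the $n$-th power of an abelian surface} (cf. Corollary \ref{corodd}). The subvarieties used for this converse are built from products of curves. A second construction extends the result of \cite{BT} to high dimension: for every $n\ge 24$ there are Lagrangian subvarieties of dimension $n$ which have irregularity exactly $2n$ and {\it no pencil of genus $\ge 2$} (cf. Theorem \ref{thmex}).

Two points are left open. We do not know whether simple abelian varieties of dimension $8,16,\dots$ can contain Lagrangian subvarieties; we only show that they would have to be Kuga--Satake factors. Also, the bound $n\ge 24$ comes from a very ampleness criterion, and we have no examples without pencils for $3\le n\le 23$.

In Section 2 we study the $2$-forms vanishing on $X$ and deduce the results above, granting Theorem \ref{thmks} and Theorem \ref{thmex}. Section 3 contains the proof of Theorem \ref{thmks}, which is purely Hodge-theoretic. Section 4, which does not depend on Section 3, contains the two constructions.

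Some related ideas should be mentioned. B. van Geemen and C. Voisin (\cite{GV}) proved a universal property of the Kuga--Satake construction for Hodge structures whose Hodge group is the full special orthogonal group. A. Soldatenkov and M. Verbitsky (\cite{SV}) obtained Clifford modules, and hence divisibility by powers of $2$, from spaces of symplectic forms which degenerate along a quadric. Neither hypothesis is available here, and Section 3 uses only the one form $\omega$. Galois closures were used to construct Lagrangian surfaces in \cite{BPS}. That a rational subvariety of a symmetric product of a surface is isotropic is due to D. Mumford (\cite{M}).

\section{Two-forms vanishing on a Lagrangian subvariety}

We work over $\C$. Subvarieties are closed, reduced and irreducible, and $\sim$ denotes isogeny. Let $A$ be an abelian variety of dimension $2n>0$ and $V=\Lie(A)$, so that $H^0(A,\Omega^p_A)=\wedge^pV^*$.

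\begin{notation}
For a subvariety $X\subset A$ and a smooth point $x\in X$, let $P_x\subset V$ be the tangent space of $X$ at $x$. Let $\ov X$ be a resolution of $X$, and
$$K(X)=\ker\big(\wedge^2V^*\to H^0(\ov X,\Omega^2_{\ov X})\big).$$
We call $X$ {\it Lagrangian} if $\dim X=n$ and $K(X)$ contains a nondegenerate form $\omega$. Orthogonals are taken with respect to $\omega$; thus $P_x^{\perp}=P_x$.
\end{notation}

\begin{defn}\label{defdec}
A subvariety $X\subset A$ is {\it decomposable} if there are nonzero abelian subvarieties $A_1,A_2\subset A$ and subvarieties $X_i\subset A_i$ such that the sum map $A_1\times A_2\to A$ is an isogeny and $X$ is a translate of $X_1+X_2$.
\end{defn}

By Poincar\'e's reducibility theorem, a proper subvariety which is invariant under a nonzero abelian subvariety is decomposable. So an indecomposable Lagrangian subvariety has finite stabilizer.

\begin{lem}\label{lemiso}
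Let $X$ be Lagrangian with finite stabilizer.

i) If $N\subset V$ is an isotropic linear subspace, then $P_x\cap N=0$ for general $x\in X$.

ii) The spaces $P_x$, for $x$ in any nonempty analytic open subset of the smooth locus of $X$, span $V$.
\end{lem}

\begin{proof}
i) Let $x$ be a smooth point where $e=\dim(P_x\cap N)$ is minimal. Lift a neighbourhood of $x$ in $X$ to $V$. The projection $V\to V/N$ has constant rank on it. After shrinking, it is therefore a submersion onto a submanifold of $V/N$, with connected fibres of dimension $e$. Let $F$ be the fibre through $x$.

The space $P_y+N$ is the same for all $y\in F$, since it is the preimage of one tangent space of the image. Hence its orthogonal $P_y\cap N^\perp$ is constant along $F$. As $N\subset N^\perp$, so is $T_yF=P_y\cap N$. Thus $F$ is open in an affine subspace, and by analytic continuation
$$x+\exp(P_x\cap N)\subset X.$$
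If $e>0$, taking the Zariski closure gives a nonzero abelian subvariety $A'$ with $x+A'\subset X$. There are only countably many $A'$, and for each of them this is a closed condition on $x$. So one $A'$ stabilizes $X$, a contradiction.

ii) A nonzero vector $v$ orthogonal to these $P_x$ lies in all of them. This contradicts i) for $N=\C v$.
\end{proof}

\begin{prop}\label{propdec}
Let $X\subset A$ be Lagrangian and $n\ge 2$. Then $X$ is indecomposable if and only if $K(X)=\C\omega$.
\end{prop}

\begin{proof}
Assume that $X$ is indecomposable and that $\eta\in K(X)$ is not a multiple of $\omega$. Write $\eta(u,v)=\omega(\phi u,v)$. Then $\phi$ is not a scalar, it is self-adjoint for $\omega$, and $\phi P_x\subset P_x^\perp=P_x$.

If $\phi$ were not diagonalizable, some polynomial $\psi$ in $\phi$ would satisfy $\psi\ne0$ and $\psi^2=0$. The image of $\psi$ is isotropic, because $\omega(\psi u,\psi v)=\omega(u,\psi^2v)=0$. By Lemma \ref{lemiso} i), $\psi P_x\subset P_x\cap\psi V=0$ for general $x$. Then $\psi=0$ by Lemma \ref{lemiso} ii), which is absurd. Hence $\phi$ is diagonalizable, with mutually orthogonal eigenspaces. We obtain an orthogonal decomposition into nonzero subspaces
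$$V=V_1\oplus V_2,\qquad P_x=(P_x\cap V_1)\oplus(P_x\cap V_2).$$
Each $P_x\cap V_i$ is isotropic in the symplectic space $V_i$, so it has dimension exactly $n_i=\frac12\dim V_i$.

Translate $X$ so that $0$ is a smooth point, and lift the germ of $X$ at $0$ to $V$. Its projection to $V_i$ has constant rank $n_i$, and the image is the germ of a submanifold $M_i\subset V_i$. The germ of $X$ lies in $M_1\times M_2$ and has the same dimension, so the two germs are equal. By Lemma \ref{lemiso} ii), the tangent spaces of $M_i$ span $V_i$.

Let $X_i$ be the Zariski closure of $\exp(M_i)$, which is irreducible, and let $A_i$ be the abelian subvariety generated by $X_i$. Then $X=X_1+X_2$. The pull-back of $\omega$ by the sum map vanishes on the smooth locus of $X_1\times X_2$. Thus the tangent spaces of $X_1$ at smooth points are orthogonal to those of $X_2$. By generic smoothness of the iterated sum maps, the tangent spaces of $X_i$ span $\Lie(A_i)$. So $\Lie(A_1)\supset V_1$ and $\Lie(A_2)\supset V_2$ are orthogonal, which forces $\Lie(A_i)=V_i$. Then $X$ is decomposable, a contradiction.

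Conversely, assume that $K(X)=\C\omega$ and that $X=X_1+X_2$ as in Definition \ref{defdec}. Write $\omega=\omega_1+\omega_{12}+\omega_2$ according to $V=\Lie(A_1)\oplus\Lie(A_2)$. Each of the three terms vanishes on $X_1\times X_2$, so only one of them is nonzero. Since $\omega$ is nondegenerate, $\omega=\omega_{12}$. The tangent spaces of $X_1$ and $X_2$ are orthogonal for this nonzero pairing, so for some $i$ those of $X_i$ do not span $\Lie(A_i)$. Then a nonzero $\alpha\in V^*$ vanishes on $X$, and $K(X)\supset\alpha\wedge V^*$ has dimension at least $3$, a contradiction.
\end{proof}

For a polarized rational Hodge structure $T$ of weight $2$ with $\dim T^{2,0}=1$, let $\KS(T)$ be its Kuga--Satake variety (\cite{KS}, \cite{D}). Its definition is recalled in Section 3. Its dimension is $2^{k-2}$, where $k=\dim_\Q T$.

\begin{thm}\label{thmks}
Let $T\subset H^2(A,\Q)$ be a Hodge substructure such that $T^{2,0}$ is spanned by one nondegenerate form. Then, for any polarization of $T$, there are integers $a,b>0$ with $A^a\sim\KS(T)^b$.
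\end{thm}

\begin{proof} See Proposition \ref{propchar} and the argument following it.\end{proof}

\begin{thm}\label{thmex}
Let $B$ be an abelian surface and $A\sim B^n$.

i) If $n\ge 2$, then $A$ contains a Lagrangian subvariety $X$ with $\dim K(X)=1$.

ii) If $n\ge 24$ and $B$ has Picard number one, then $X$ can be chosen so that moreover $h^0(\ov X,\Omega^1_{\ov X})=2n$.
\end{thm}

\begin{proof}
All these properties pass from $X$ to its image under an isogeny. So it is enough to treat one abelian variety in the isogeny class. See Proposition \ref{propcurves} and Theorem \ref{thmgalois}.
\end{proof}

We can now prove the statements of the Introduction.

\begin{thm}\label{thmmain}
Let $A$ be an abelian variety of dimension $2n$, and let $X\subset A$ be an indecomposable Lagrangian subvariety for $\omega$. Let $T\subset H^2(A,\Q)$ be the smallest Hodge substructure with $\omega\in T_\C$.

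i) One has $T^{2,0}=\C\omega$, and $A^a\sim\KS(T)^b$ for some $a,b>0$.

ii) If $2n=2^sm$ with $m$ odd, then $A$ is isogenous to the $m$-th power of an abelian variety of dimension $2^s$.
\end{thm}

\begin{proof}
The kernel of $H^2(A,\Q)\to H^2(\ov X,\Q)$ is a Hodge substructure with $(2,0)$-part $K(X)$. It contains $T$. One has $K(X)=\C\omega$, trivially if $n=1$ and by Proposition \ref{propdec} otherwise. So i) follows from Theorem \ref{thmks}.

Write $A\sim\prod A_j^{a_j}$, where the $A_j$ are simple and pairwise non-isogenous. Let $c$ be the greatest common divisor of the $a_j$, and $A_0=\prod A_j^{a_j/c}$. By i), the vector of multiplicities of the simple factors of $\KS(T)$ is a rational multiple of the primitive vector $(a_j/c)$, hence an integral multiple. So $\KS(T)$ is isogenous to a power of $A_0$, and $\dim A_0$ is a power of $2$. Since $A\sim A_0^c$, it follows that $m$ divides $c$.
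\end{proof}

\begin{cor}\label{corodd}
Let $n$ be odd. An abelian variety of dimension $2n$ contains an indecomposable Lagrangian subvariety if and only if it is isogenous to the $n$-th power of an abelian surface.
\end{cor}

\begin{proof}
For $n=1$ take a smooth ample curve. For $n\ge 3$ combine Theorem \ref{thmmain} ii), Theorem \ref{thmex} i) and Proposition \ref{propdec}.
\end{proof}

\begin{cor}\label{corsimple}
Let $A$ be a simple abelian variety of dimension $2n$, where $n$ is not a power of $2$.

i) $A$ contains no Lagrangian subvariety.

ii) For every subvariety $X\subset A$ of dimension $\ge n$, one has $K(X)=0$. If $A$ has Picard number one, then $H^2(A,\Q)\to H^2(\ov X,\Q)$ is injective.
\end{cor}

\begin{proof}
Every subvariety of $A$ is indecomposable, so i) follows from Theorem \ref{thmmain} ii).

For ii), by taking general hyperplane sections we may assume that $\dim X=n$. We use a theorem of Z. Ran (\cite{R}, Section II): a nonzero decomposable holomorphic $n$-form on a simple abelian variety does not vanish identically on a subvariety of dimension $n$. Let $\eta\in K(X)$ have rank $2\rho>0$. By i), $\rho<n$. The image of each $P_x$ in $V/\ker\eta$ is isotropic, so it has dimension $\le\rho$. Thus the product of $\rho+1$ independent linear forms on $V/\ker\eta$ vanishes on $X$. Completing these to $n$ independent forms on $V$ contradicts Ran's theorem.

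It follows that the kernel of $H^2(A,\Q)\to H^2(\ov X,\Q)$ consists of divisor classes. It contains no ample class, whence the last assertion.
\end{proof}

\begin{cor}\label{corpencil}
For every $n\ge 24$ there is a Lagrangian subvariety $X$ of dimension $n$ in an abelian variety such that $\ov X$ does not map onto any curve of genus $\ge 2$.
\end{cor}

\begin{proof}
Take $X$ as in Theorem \ref{thmex} ii). Since $K(X)$ contains no nonzero decomposable form, $V^*\to H^0(\ov X,\Omega^1_{\ov X})$ is injective, hence bijective. A map onto a curve of genus $\ge2$ would give two independent $1$-forms with zero product, that is, a nonzero decomposable element of $K(X)$.
\end{proof}

\section{Hodge Structures Generated by a Symplectic Form}

We begin by recalling what we need from \cite{KS} and \cite{D}. Let $T$ be as in Theorem \ref{thmks}, with a polarization $q$. The Hodge structure of $T$ defines a homomorphism from the circle to ${\rm SO}(T_{\mathbb R})$, with $z$ acting on the part of type $(p,p')$ by $z^{p-p'}$. It lifts to ${\rm Spin}(T_{\mathbb R})$. Left multiplication then makes the even Clifford algebra $C^+(T)$ a polarizable Hodge structure of weight one, and $\KS(T)$ is defined up to isogeny by $H^1(\KS(T),\Q)=C^+(T)$.

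\begin{notation}
Put $H=H^1(A,\Q)$ and $H'=C^+(T)$. Let $G$ be the Hodge group of $H\oplus H'\oplus T$, that is, the smallest $\Q$-subgroup of ${\rm GL}(H)\times{\rm GL}(H')\times{\rm GL}(T)$ through which the circle acts. It is connected and reductive. Let $\fg$ be its complex Lie algebra, and let $\mu\in\fg$ be the element which acts on the part of type $(p,p')$ by $(p-p')/2$.
\end{notation}

The group $G$ preserves the polarizations and the inclusion $T\subset\wedge^2H$. It acts on $H'$ and $T$ through a single homomorphism $G\to{\rm Spin}(T)$. So the action of an element of $\fg$ on $H$ determines its action on $T$, and therefore on $H'$. In other words, $\fg$ acts faithfully on $H_\C$.

\begin{defn}\label{defspecial}
An element $\nu\in\fg$ is {\it special} if the following hold.

a) $\nu$ is semisimple on $H_\C$, with eigenvalues $\pm\frac12$. Let $H_+(\nu)$ be the eigenspace for $\frac12$.

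b) On $T_\C$ it has the simple eigenvalues $1$ and $-1$, and its other eigenvalues are $0$.

c) The eigenspace for $1$ in $T_\C$ is spanned by a nondegenerate element $e_\nu$ of $\wedge^2H_+(\nu)$.
\end{defn}

The hypothesis of Theorem \ref{thmks} says that $\mu$ is special. Since $G$ and $T\subset\wedge^2H$ are defined over $\Q$, the set of special elements is stable under ${\rm Aut}(\C)$ as well as under conjugation by $G(\C)$. Fix a Cartan subalgebra $\ft\subset\fg$.

\begin{lem}\label{lemspan}
The special elements of $\ft$ span $\ft$.
\end{lem}

\begin{proof}
The element $2\mu$ is the derivative of a cocharacter of $G_\C$. The images of its conjugates under ${\rm Aut}(\C)$ generate a closed subgroup which is defined over $\Q$ and contains the circle. This subgroup is $G_\C$. So the special elements generate $\fg$ as a Lie algebra.

Write $\fg=\fz\oplus\bigoplus\fg_j$, with $\fz$ the centre and the $\fg_j$ simple, and correspondingly $\ft=\fz\oplus\bigoplus\ft_j$. The span of the special elements of $\ft$ is stable under the Weyl group. The $\ft_j$ are nontrivial, irreducible and pairwise non-isomorphic representations of that group. So the span is $\fz'\oplus\bigoplus_{j\in J}\ft_j$ for some $\fz'\subset\fz$ and some $J$. Every special element is conjugate to one in $\ft$, hence lies in the ideal $\fz'\oplus\bigoplus_{j\in J}\fg_j$. This ideal must then be $\fg$.
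\end{proof}

For special $\nu\in\ft$, the line $\C e_\nu$ is a weight space of $T_\C$. Denote its weight by $\epsilon_\nu\in\ft^*$, so that $\epsilon_\nu(\nu)=1$. As $q$ is invariant, the eigenline of $\nu$ for $-1$ has weight $-\epsilon_\nu$. Let $m(\chi)$ be the multiplicity of $\chi\in\ft^*$ as a weight of $H_\C$.

\begin{lem}\label{lemflip}
Let $\nu\in\ft$ be special and let $\chi$ be a weight of $H_\C$. Then
$$m\big(\chi-2\chi(\nu)\epsilon_\nu\big)=m(\chi).$$
\end{lem}

\begin{proof}
The polarization of $H$ gives $m(-\chi)=m(\chi)$, so we may assume that $\chi(\nu)=\frac12$. By c), contraction with $e_\nu$ is an isomorphism $H_+(\nu)^*\to H_+(\nu)$. It raises weights by $\epsilon_\nu$. Thus $m(\chi)=m(\epsilon_\nu-\chi)=m(\chi-\epsilon_\nu)$.
\end{proof}

\begin{lem}\label{lembasis}
There is a basis $\nu_1,\dots,\nu_r$ of $\ft$ consisting of special elements, whose dual basis is $\epsilon_i=\epsilon_{\nu_i}$. The nonzero weights of $T_\C$ are the $\pm\epsilon_i$, each with multiplicity one.
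\end{lem}

\begin{proof}
By Lemma \ref{lemspan}, choose a basis of special elements. By b), $\epsilon_i(\nu_j)\in\{0,1,-1\}$. Suppose that $\epsilon_i(\nu_j)=\delta=\pm1$. Let $\chi$ be a weight of $H_\C$ with $\chi(\nu_i)=\frac12$. By Lemma \ref{lemflip}, $\chi-\epsilon_i$ is also a weight. So $\chi(\nu_j)$ and $\chi(\nu_j)-\delta$ both lie in $\{\pm\frac12\}$, which gives $\chi(\nu_j)=\delta/2$. The weights being symmetric under $\chi\mapsto-\chi$, we get $\chi(\nu_j)=\delta\chi(\nu_i)$ for all weights of $H_\C$. By faithfulness $\nu_j=\delta\nu_i$, and so $i=j$. This proves the first assertion.

By b), any weight of $T_\C$ other than the $\pm\epsilon_i$ vanishes on all the $\nu_i$, and is therefore zero.
\end{proof}

\begin{prop}\label{propchar}
On each of $H_\C$ and $H'_\C$, the weights of $\ft$ are the $2^r$ elements $\frac12(\pm\epsilon_1\pm\dots\pm\epsilon_r)$, and they all occur with the same multiplicity.
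\end{prop}

\begin{proof}
By a) and Lemma \ref{lembasis}, every weight of $H_\C$ has this form. By Lemma \ref{lemflip}, changing any one sign preserves the multiplicity.

For $H'$, choose $e_i,f_i\in T_\C$ of weights $\epsilon_i,-\epsilon_i$, with $e_if_i+f_ie_i=1$ in the Clifford algebra. One has $e_i^2=f_i^2=0$, and $e_i,f_i$ anticommute with the other weight vectors of $T_\C$. The element $h_i=e_if_i-\frac12$ of the spin Lie algebra acts on $T_\C$ as $\nu_i$ does. Thus $\nu_i$ acts on $H'_\C$ as left multiplication by $h_i$. Since $h_i^2=\frac14$, the weights have the stated form. Finally $u_i=e_i+f_i$ has square $1$, anticommutes with $h_i$, and commutes with $h_j$ for $j\ne i$. So the automorphism $y\mapsto u_iyu_i$ of $C^+(T)_\C$ changes exactly the $i$-th sign of a weight.
\end{proof}

We are now in a position to prove Theorem \ref{thmks}.

\begin{proof}
Let $a=\dim H'$ and $b=\dim H$. By Proposition \ref{propchar}, the representations $H^{\oplus a}$ and $H'^{\oplus b}$ of the connected reductive group $G$ have the same character. They are isomorphic over $\C$, and therefore over $\Q$. A $G$-equivariant isomorphism between them is an isomorphism of Hodge structures of weight one. It gives an isogeny $A^a\sim\KS(T)^b$.
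\end{proof}

\begin{remark}
The integer $r$ is the rank of the Hodge group of $A$, and Proposition \ref{propchar} shows that $2^r$ divides $4n$. For Hodge-general $A$ one has $r=2n$, which is possible only if $n=1$. This is the case treated in \cite{AC}.
\end{remark}

\section{The Constructions in Powers of an Abelian Surface}

Let $B$ be an abelian surface, $V_B=\Lie(B)$, and $\omega_B$ a nonzero holomorphic $2$-form on $B$. For the first construction let $n\ge2$. Let $p_0,\dots,p_n$ be the projections $B^{n+1}\to B$ and $\sigma=\sum p_i$. Let $A\cong B^n$ be the quotient of $B^{n+1}$ by the diagonal. The form
\begin{gather}\label{eqomega}
\omega=(n+1)\sum_ip_i^*\omega_B-\sigma^*\omega_B
\end{gather}
is the tensor product of $\omega_B$ with the quadratic form $\sum_{i<j}(t_i-t_j)^2$. So it descends to a nondegenerate form on $A$. For lines $\ell_0,\dots,\ell_n,\ell\subset V_B$, with the $\ell_i$ pairwise distinct, put
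$$P(\ell_0,\dots,\ell_n;\ell)=\{v\in\ell_0\oplus\dots\oplus\ell_n\;|\;\sigma(v)\in\ell\}.$$
This space has dimension $n$ and injects into $\Lie(A)$, and $\omega$ vanishes on it.

\begin{lem}\label{lemlinear}
A holomorphic $2$-form on $A$ which vanishes on all the spaces $P(\ell_0,\dots,\ell_n;\ell)$ is a multiple of $\omega$.
\end{lem}

\begin{proof}
Let $\eta$ be its pull-back to $V_B^{n+1}$. For $i\neq j$, let $\eta_{ij}$ be the pairing which it induces between the $i$-th and $j$-th factors. On $\ell_0\oplus\dots\oplus\ell_n$ one has $\eta\wedge\sigma^*\lambda=0$ for all $\lambda\in V_B^*$. So $\eta=c\,\sigma^*\omega_B$ there, with $c=c(\ell_0,\dots,\ell_n)$.

For generators $v_i\in\ell_i$ and any $i\ne j$, we have $c=\eta_{ij}(v_i,v_j)/\omega_B(v_i,v_j)$. Since $n+1\ge3$, the function $c$ is independent of each $\ell_k$, hence constant. Thus $\eta=c\,\sigma^*\omega_B+\sum c_ip_i^*\omega_B$. The diagonal lies in the kernel of $\eta$, which gives $c_i=-(n+1)c$.
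\end{proof}

\begin{prop}\label{propcurves}
There is a Lagrangian subvariety $X\subset A$ with $K(X)=\C\omega$.
\end{prop}

\begin{proof}
Let $C\subset B$ be a smooth ample curve. Its Gauss map is surjective, and so is $\sigma:C^{n+1}\to B$. For general $y=(y_i)\in C^{n+1}$ and a line $\ell$, write $P(y,\ell)=P(T_{y_0}C,\dots,T_{y_n}C;\ell)$. By Lemma \ref{lemlinear}, a form which is not a multiple of $\omega$ is nonzero on $P(y,\ell)$ for general $(y,\ell)$. The space of forms has finite dimension. So we can choose successively finitely many pairs $(y^a,\ell^a)$ such that only the multiples of $\omega$ vanish on all the $P(y^a,\ell^a)$. We may also require that the points $b^a=\sigma(y^a)$ be distinct, and that their fibres in $C^{n+1}$ have codimension $2$.

In a sufficiently ample linear system on $B$, consider the curves containing the length two subschemes $(b^a,\ell^a)$. This subsystem has no base points other than the $b^a$, its image has dimension $2$, and its general member $D$ is smooth at the $b^a$. Its pull-back to $C^{n+1}$ has no fixed component. By Bertini's theorem, $W=\sigma^{-1}(D)\subset C^{n+1}$ is irreducible. At $y^a$ it is smooth, with tangent space $P(y^a,\ell^a)$.

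The image $X$ of $W$ in $A$ therefore has dimension $n$, and $K(X)\subset\C\omega$. Each of $p_0,\dots,p_n,\sigma$ maps $W$ into a curve, so $\omega\in K(X)$ by \eqref{eqomega}.
\end{proof}

We turn to the examples without pencils. From now on $d=n+1\ge25$, and we are given an isogeny class of abelian surfaces of Picard number one. It contains a principally polarized surface. Pulling back by a cyclic isogeny of degree $d$, we get a surface $B'$ with an ample line bundle $L$ of type $(1,d)$. The class of $L$ generates ${\rm NS}(B')$. The translations preserving $L$ form a group $(\Z/d)^2$, so there is a point $\tau$ of order $2$ with $t_\tau^*L\not\cong L$.

\begin{notation}
Let $\pi:B'\to B=B'/\langle\tau\rangle$ and $\sV=\pi_*L$, a bundle of rank $2$ with Chern classes $c_1,c_2$. Let $\PP\cong\PP^n$ be the space of lines in $H^0(\sV)=H^0(L)$. For $s\in\PP$, let $Z(s)\subset B$ be the zero scheme.
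\end{notation}

\begin{lem}\label{lembundle}
i) $c_2=d$ and $c_1^2=4d$.

ii) If $\xi\subset B$ is a subscheme of length $l$ and $4l+1\le d$, then $H^0(\sV)\to H^0(\sV|_\xi)$ is surjective. In particular this holds for $l\le6$.

iii) If $Z(s)$ is finite, then it determines $s\in\PP$.
\end{lem}

\begin{proof}
Part i) follows from $\pi^*\sV=L\oplus t_\tau^*L$ and $L^2=2d$.

For ii) we use the theorem of Beltrametti and Sommese \cite{BS}. If $L$ is nef on a smooth projective surface and $L^2\ge4k+5$, then either the sections of $K+L$ surject onto every subscheme of length $k+1$, or there is an effective divisor $D$ with
$$L\cdot D-k-1\le D^2<L\cdot D/2<k+1.$$
On $B'$ a nonzero effective divisor is numerically a positive integral multiple of $L$, so $D^2<L\cdot D/2$ is impossible. Apply this to $\pi^{-1}(\xi)$, with $k=2l-1$.

For iii), tensoring the Koszul complex of $s$ with $\sV$ gives
$$0\to\sV^*\to\sV\otimes\sV^*\to\sV\otimes I_{Z(s)}\to0.$$
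Here $H^1(\sV^*)=H^1(L^{-1})=0$, and ${\rm End}(\sV)={\rm Hom}(\pi^*\sV,L)=\C$. Hence $H^0(\sV\otimes I_{Z(s)})$ is spanned by $s$.
\end{proof}

By Lemma \ref{lembundle} ii), the sections which vanish on some member of an $e$-dimensional family of subschemes of length $l\le6$ form a set of codimension $\ge2l-e$ in $\PP$. We apply this to the first order neighbourhoods of points, for which $(l,e)=(3,2)$. We also apply it to the curvilinear subschemes with local lengths $(4)$, $(3,2)$ and $(2,2,2)$, for which $(l,e)=(4,5)$, $(5,7)$ and $(6,9)$.

We obtain an open set $U\subset\PP$, with complement of codimension $\ge3$, such that for $s\in U$ the scheme $Z(s)$ contains no subscheme of these four kinds. Then $Z(s)$ is finite of length $d$ and curvilinear. Its nonreduced part is empty or has local lengths $(2)$, $(2,2)$ or $(3)$. By the same count, the last two cases occur in codimension $\ge2$. Define
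$$\sX=\Big\{(s,x_1,\dots,x_d)\in U\times B^d\;\Big|\;\sum_i[x_i]=[Z(s)]\Big\}$$
with its reduced structure. The symmetric group $S_d$ acts on $\sX$, and $\rho:\sX\to U$ is the quotient map. Let $R_{ij}\subset\sX$ be the subscheme where $x_i=x_j$.

\begin{lem}\label{lemlocal}
$\sX$ is smooth. For $i\neq j$, $R_{ij}$ is a smooth divisor, fixed pointwise by the transposition $(ij)$.
\end{lem}

\begin{proof}
Near a point of length $c\ge2$ of $Z(s_0)$, choose analytic coordinates $(u,v)$ and a trivialization of $\sV$ in which $s_0=(u^c,v)$. For $s$ near $s_0$, the implicit function theorem and Weierstrass preparation give local equations
\begin{gather}\label{eqlocal}
f_s(u)=0,\qquad v=g_s(u)
\end{gather}
for $Z(s)$, with $f_s$ a monic polynomial of degree $c$. The derivative of $f_s$ at $s_0$ in the direction $(\dot s_1,\dot s_2)$ is $\dot s_1(u,0)$ modulo $u^c$. By Lemma \ref{lembundle} ii), the coefficients of the polynomials $f_s$, taken at all the nonreduced points together, are part of a coordinate system on $\PP$ at $s_0$.

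Locally $\sX$ is obtained by replacing these coefficients by the ordered roots $u_i=u(x_i)$. So $\sX$ is smooth. By \eqref{eqlocal}, the ideal of $R_{ij}$ is generated by $u_i-u_j$.
\end{proof}

Let $\Pi\subset\PP$ be a general plane, so that $\Pi\subset U$, and let $h$ denote the hyperplane class and its pull-backs. Let $Z=\{(s,x)\,|\,s(x)=0\}\subset\Pi\times B$. It is a smooth surface by Bertini's theorem, it is finite of degree $d$ over $\Pi$, and its class is $c_2+c_1h+h^2$. Hence on $Z$
\begin{gather}\label{eqnumbers}
h^2=d,\qquad c_1h=4d,\qquad c_1^2=4d,\qquad c_2=d.
\end{gather}
Differentiating along $B$ gives a homomorphism $ds:V_B\otimes\sO_Z\to\sV(h)|_Z$, which has rank $\ge1$ everywhere. Let $R\subset Z$ be the divisor of $\det(ds)$, given by $f_s'(u)=0$ in the notation of \eqref{eqlocal}. Its class is $c_1+2h$, so
\begin{gather}\label{eqR}
R\cdot h=6d,\qquad R^2=24d.
\end{gather}

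\begin{lem}\label{lemmono}
i) $\sX$ is irreducible.

ii) If $4m+1\le d$, then $(x_1,\dots,x_m):\sX\to B^m$ is dominant, and $\sX/S_{d-m}$ is birational over $B^m$ to $B^m\times\PP^{n-2m}$.
\end{lem}

\begin{proof}
Consider the variety of tuples $(s,x_1,\dots,x_m)$ where $s\in\PP$ and the $x_i$ are distinct zeros of $s$. By Lemma \ref{lembundle} ii), it is the projectivization of a vector bundle of rank $d-2m$ over the space of $m$ distinct points of $B$. In particular it is irreducible.

For $m=2$ this says that the monodromy group of the zeros of $s$ is doubly transitive. By \eqref{eqR} the divisor $R$ is nonempty, so it maps onto a curve in $\Pi$. At a general point of this curve, the nonreduced part of $Z(s)$ has length $2$. Thus the monodromy group contains a transposition, and it is $S_d$. This proves i), and ii) follows.
\end{proof}

By Bertini's theorem $Y=\rho^{-1}(\Pi)$ is a smooth irreducible projective surface, and each $R_{ij}$ cuts a smooth curve on it, which we still denote by $R_{ij}$.

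\begin{lem}\label{lemint}
Let $N=(d-2)!$. On $Y$ one has
$$R_{12}^2=-6dN,\qquad R_{12}\cdot R_{34}=\frac{36dN}{d-2}.$$
\end{lem}

\begin{proof}
Let $z_i:Y\to Z$ be the map $(s,x_i)$, which is finite of degree $(d-1)!$. Since $f'_s(u_i)=\prod_{j\ne i}(u_i-u_j)$, the product being over the other roots of $f_s$, we have
$$z_i^*R=\sum_{j\ne i}R_{ij}.$$
By symmetry $z_{1*}R_{12}=z_{2*}R_{12}=NR$. From \eqref{eqR} we get
\begin{gather}\label{eqproj}
R_{12}\cdot h=6dN,\qquad R_{12}\cdot z_1^*R=R_{12}\cdot z_2^*R=24dN.
\end{gather}

The kernel of $ds$ defines a morphism $\kappa:R\to\PP(V_B)=\PP^1$. Its fibre over a general point $[v]$ is the zero scheme of the section $ds(v)$ of $\sV(h)|_Z$. By \eqref{eqnumbers}, $\deg\kappa=c_2+c_1h+h^2=6d$. The derivative of $x_1-x_2$ identifies the normal bundle of $R_{12}$ in $Y$ with the bundle of tangent lines to $Z(s)$ at $x_1$, that is, with $(\kappa z_1)^*\sO(-1)$. Hence $R_{12}^2=-6dN$.

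The divisor $\sum_iz_i^*R$ is the pull-back of the image of $R$ in $\Pi$, a cycle of degree $6d$. So $\sum_{i<j}R_{ij}$ is numerically equivalent to $3dh$. On the other hand
$$\sum_{i<j}R_{ij}=z_1^*R+z_2^*R-R_{12}+\sum_{3\le i<j}R_{ij}.$$
Intersecting with $R_{12}$ and using \eqref{eqproj}, we find
$$18d^2N=48dN+6dN+\binom{d-2}{2}R_{12}\cdot R_{34},$$
which is the second formula.
\end{proof}

Let $X\subset B^d$ be the closure of the image of $\sX$. By Lemma \ref{lembundle} iii), $\sX\to X$ is birational, so $\dim X=n$. We take for $\ov X$ a smooth projective $S_d$-equivariant compactification of $\sX$ which maps to $X$.

\begin{lem}\label{lemanti}
Let $p$ be an integer with $2p\le d$ and $6(p-1)>d-2$. If a holomorphic $1$-form $\alpha$ on $\ov X$ changes sign under each of $(12),(34),\dots,(2p-1,2p)$, then $\alpha=0$.
\end{lem}

\begin{proof}
Suppose that $\alpha\ne0$. For general $\Pi$, its restriction to $Y$ is nonzero. By Lemma \ref{lemlocal}, its pull-back to each component of $D=R_{12}+R_{34}+\dots+R_{2p-1,2p}$ is zero. By Lemma \ref{lemint},
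$$D^2=6pdN\Big(\frac{6(p-1)}{d-2}-1\Big)>0.$$
The real $(1,1)$-class of $\sqrt{-1}\,\alpha\wedge\bar\alpha$ on $Y$ has positive degree with respect to a K\"ahler class, so it is nonzero. It is orthogonal to $D$ and has square zero. This contradicts the Hodge index theorem.
\end{proof}

\begin{thm}\label{thmgalois}
Let $A\cong B^n$ be the kernel of the sum map $B^d\to B$. A translate of $X$ is a Lagrangian subvariety of $A$, with $\dim K(X)=1$ and $h^0(\ov X,\Omega^1_{\ov X})=2n$.
\end{thm}

\begin{proof}
An $S_d$-invariant holomorphic form on $\sX$ descends to a holomorphic form on $U$. Indeed, outside a set of codimension $2$ the map $\rho$ is locally \'etale or a simple double cover, and there the assertion is clear. The form then extends to $\PP$, so it vanishes if its degree is positive. It follows that $\sum x_i$ is constant on $X$, and that $\omega=\sum x_i^*\omega_B$ vanishes on $X$. After a translation, $X\subset A$. On $A$ the form $\omega$ is the tensor product of $\omega_B$ with a positive definite quadratic form, so it is nondegenerate. Thus $X$ is Lagrangian.

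Next we compute $K(X)\subset\wedge^2(V_B^*\otimes E)$, where $E$ is the standard representation of $S_d$. Every irreducible constituent of this space occurs in $\C^d\otimes\C^d$, so it has a nonzero vector fixed by the subgroup $S_{d-2}$ which fixes $1$ and $2$. Under that subgroup, $E$ is the sum of a trivial representation of dimension $2$, given by the coordinates $x_1,x_2$, and the standard representation $E'$ of $S_{d-2}$. The only invariant in $E'\otimes E'$ is symmetric. Hence the $S_{d-2}$-invariant $2$-forms on $A$ are
$$(x_1,x_2)^*H^0(B^2,\Omega^2_{B^2})\oplus\C\omega.$$
By Lemma \ref{lemmono} ii), the first summand meets $K(X)$ trivially. So the $S_d$-module $K(X)/\C\omega$ has no nonzero $S_{d-2}$-invariant vector, and it is zero.

It remains to compute the irregularity. Put $m=\lfloor(d+4)/6\rfloor$ and $p=m+1$. Since $d\ge25$, we have
$$4m+1\le d,\qquad 2p\le d,\qquad 6(p-1)>d-2.$$
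Let $F\subset H^0(\ov X,\Omega^1_{\ov X})$ be an irreducible $S_d$-submodule. Let $\lambda$ be the corresponding partition of $d$ and $\lambda'$ its conjugate. We use Young's rule (\cite{FH}, Section 4.3): the representation attached to $\lambda$ has a nonzero vector fixed by the Young subgroup of a partition $\beta$ exactly when $\lambda$ dominates $\beta$. Tensoring with the sign, it contains the sign character of that subgroup exactly when $\lambda'$ dominates $\beta$.

If $\lambda_1\le d-p$, then $(d-p,p)$ dominates $\lambda$, so $\lambda'$ dominates $(2^p,1^{d-2p})$. Then $F$ contains a nonzero form which changes sign under $p$ disjoint transpositions, contrary to Lemma \ref{lemanti}. Therefore $\lambda_1\ge d-m$. So $\lambda$ dominates $(d-m,1^m)$, and $F$ contains a nonzero form $\alpha$ fixed by $S_{d-m}$.

Being closed, $\alpha$ has near each point a holomorphic primitive which is invariant under the stabilizer of the point. So it defines a holomorphic $1$-form on a resolution of $\ov X/S_{d-m}$. By Lemma \ref{lemmono} ii), $\alpha$ is pulled back from $B^m$. Since $F$ is irreducible, all of $F$ is pulled back from $A$. Thus $H^0(A,\Omega^1_A)\to H^0(\ov X,\Omega^1_{\ov X})$ is surjective. It is injective because $K(X)$ contains no nonzero decomposable form. Hence $h^0(\ov X,\Omega^1_{\ov X})=2n$.
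\end{proof}

\end{document}
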